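\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Bb}{\overline{B}}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\ty}{\tilde y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Generalized Godbillon--Vey classes and the\\ characteristic map in Hopf cyclic cohomology}
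\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The periodic Hopf cyclic cohomology of the Hopf algebra $\Hc_n$ is the Gelfand--Fuks cohomology of formal vector fields. It is an old problem whether these universal classes stay independent on actual foliations. We prove that the generalized Godbillon--Vey classes $h_1h_Ic_J$ are linearly independent on real analytic foliations of codimension $n$. Here $J$ ranges over all partitions of $n$, and $I$ over all subsets of $\{2,\dots,n-1\}$ whose odd elements are at most $n/3-2$. After one class is deleted for each $I$, they vary continuously and independently. It follows that the characteristic map of $\Hc_n$ is injective on their span. The same construction gives, in every codimension $n\ge2$, a family of real foliations with nonzero Fuks--Lodder--Kotschick class.
\end{abstract}

\section*{Introduction}

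The Hopf algebra $\Hc_n$ of Connes and Moscovici~\cite{CM}, and its analogues for the other primitive pseudogroups constructed by Moscovici and Rangipour~\cite{MR}, supply universal transverse characteristic classes. These are mapped to the cyclic cohomology of the crossed product on which the Hopf algebra acts, and a computation of Hopf cyclic cohomology does not say which of them survive. For $\Hc_n$ this is the classical question whether the homomorphism
\[
\Delta: H^*(W_n)\longrightarrow H^*(\Bb\Gamma_n;\R)
\]
of Bott and Haefliger~\cite{BH} is injective. Here $\Bb\Gamma_n$ classifies Haefliger structures of codimension $n$ with framed normal bundle, and
\[
W_n=\wedge(h_1,\dots,h_n)\otimes\R[c_1,\dots,c_n]/(\text{weight}>n),\qquad dh_i=c_i ,
\]
is the truncated Weil algebra, in which $c_i$ has weight $i$. It computes the Gelfand--Fuks cohomology~\cite{Fuks}.

This paper concerns the \emph{generalized Godbillon--Vey classes}
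\[
h_1h_Ic_J,\qquad I\subset\{2,\dots,n\},\quad J\text{ a partition of }n,
\]
which are the elements of the Vey basis of $H^*(W_n)$ divisible by $h_1$. Locally homogeneous foliations show that the classes $h_1h_Ic_1^n$ are independent, together with some further families (Baker~\cite{Baker}, Kamber--Tondeur~\cite{KT}). Continuous variation was found by Thurston~\cite{Th} for $n=1$, by Rasmussen~\cite{Ra} for $n=2$, and by Heitsch~\cite{He} for many classes in higher codimension. Heitsch's numbers are residues at matrices whose eigenvalues have even multiplicity, and for large $n$ they do not separate the monomials $c_J$. General nontriviality statements were announced by Fuks~\cite{F77}, but to our knowledge no complete proof has appeared. The survey~\cite{Hu} reports that the known results have changed little since the 1980s.

Our results treat all partitions $J$ at once. They hold for real analytic Haefliger structures, hence also for smooth ones. Let $k(I)$ be the largest odd element of $I$, and $k(I)=0$ if there is none. Call $I$ \emph{admissible} if $n\notin I$ and either $k(I)=0$ or $3k(I)+6\le n$.

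\begin{theorem}\label{A}
Let $n\ge2$. The classes $h_1h_Ic_J$, with $I$ admissible and $J$ any partition of $n$, are linearly independent in $H^*(\Bb\Gamma_n;\R)$.
\end{theorem}

These classes occupy degrees from $2n+1$ up to the order of $n^2$. By inspection of the Vey bases they include all of $H^{2n+4}(W_n)$ for $n\ge3$, and all of the unframed group $H^{2n+6}(WO_n)$ for $n\ge15$. The characteristic homomorphism is therefore injective on these groups.

\begin{theorem}\label{B}
Let $n\ge3$, and let $\alpha_1,\dots,\alpha_d$ be the classes $h_1h_Ic_J$ of a given degree $q$ with $I$ admissible and $c_J\neq c_n$. Then
\[
(\alpha_1,\dots,\alpha_d):H_q(\Bb\Gamma_n;\Z)\longrightarrow\R^d
\]
is surjective.
\end{theorem}

For larger odd indices we obtain almost all of the classes.

\begin{theorem}\label{C}
There is a sequence $\epsilon_n\to0$ such that, for every $q\le 4n-4\sqrt n\log n$, the generalized Godbillon--Vey classes of degree $q$ span a subspace of $H^q(\Bb\Gamma_n;\R)$ whose dimension is at least $1-\epsilon_n$ times their number.
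\end{theorem}

We do not prove that $\Delta$ is injective. The classes not divisible by $h_1$, among them all the rigid ones, are not considered here, and for non-admissible $I$ our results are partial.

\medskip

The cycles are built in three steps. We first show that a cycle with boundary can be closed up, without changing its generalized Godbillon--Vey numbers, if the boundary carries a nonsingular transverse vector field and becomes null-homologous on dividing by that field. The proof rescales the field. In codimension one this is the ``analytic cap'' of Kitano, Mitsumatsu and Morita~\cite{KMM}, and it goes back to the familiar fact that dilations kill the homology of translations.

Next, we take the flat plane bundles over products of surfaces used in~\cite{He}, but keep their linear vector field transverse to the leaves, and compute a residue by Bott's method~\cite{Bott}.

Finally, we let the time for which this field flows be a function on a product of projective foliations. The residue then pairs with homology with coefficients in functions, where the Chern numbers of all products of projective spaces are visible. This pairing is the one behind the Weil operators of Heitsch and Hurder~\cite{HH}. For each $I$ exactly one class escapes the construction. We detect it with the theorem of Borel and Yang~\cite{BY} on the cohomology of $\SL_r(\Q)$.

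\medskip

The first application returns to $\Hc_n$. Let $F\R^n$ be the frame bundle, and identify $HP^*(\Hc_n;\C_\delta)$ with $H^*(W_n)\otimes\C$ as in~\cite{CM}.

\begin{corollary}\label{D}
The characteristic map
\[
\chi:HP^*(\Hc_n;\C_\delta)\longrightarrow HP^*\big(C_c^\infty(F\R^n)\rtimes\Diff\R^n\big)
\]
is injective on the span of the classes of Theorem~\ref{A}.
\end{corollary}

The second concerns the class $\dot h_1h_1c_1^n$ of degree $2n+2$ attached to a one-parameter family of foliations, where the dot is the derivative in the parameter~\cite{Fuks,Ko}. It is called the Fuks--Lodder--Kotschick class. Asuke~\cite{As} gives transversely holomorphic examples, and records that no real example with nonzero class seems to be known.

\begin{theorem}\label{E}
For every $n\ge2$ there is a one-parameter family of real foliations of codimension $n$ on an open manifold whose Fuks--Lodder--Kotschick class is nonzero.
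\end{theorem}

\tableofcontents

\section{Closing up relative cycles}

From now on $\Gamma_n$ is the groupoid of germs of orientation preserving real analytic diffeomorphisms of $\R^n$. For an open subgroupoid $\Gc$, we write $\Bb\Gc$ for the bundle of oriented normal frames over $B\Gc$. The spaces we use are manifolds, or are glued from products of manifolds with simplices. Forms on them are compatible families of smooth forms, as in~\cite{BSS,Du}.

\subsection{Adapted connections}

On a foliated space of codimension $n$, let $\Nc$ be the differential ideal generated by the $1$-forms that vanish on the leaves. Thus $\Nc^{n+1}=0$. Let $\theta$ be the matrix of a Bott connection in a given framing. Its curvature $\Omega$ has entries in $\Nc$. We normalize the Chern forms by $\sum c_i=\det(1+\Omega)$, and $h_i$ is the transgression of $c_i$. Then
\begin{equation}\label{hmod}
h_1=\tr\theta,\qquad h_i\equiv\varepsilon_i\tr\theta^{2i-1}\pmod\Nc ,
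\end{equation}
with nonzero constants $\varepsilon_i$ independent of $n$. Throughout, $\alpha$ denotes a homogeneous cocycle
\begin{equation}\label{alpha}
\alpha=\sum_{I\subset\{2,\dots,n\}}h_1h_IQ_I ,
\end{equation}
where each $Q_I$ is a polynomial of weight $n$ in the $c_i$. The corresponding form is written $\alpha(\theta)$.

Write the points of $\R^n$ as $(u,z)\in\R^{n-1}\times\R$. Let $\Ac\subset\Gamma_n$ consist of the germs
\[
(u,z)\longmapsto\big(g(u),\,2^pz+f(u)\big),\qquad p\in\Z .
\]
Let $\Gc\subset\Ac$ be given by $p=0$, and $\Gc^0\subset\Gc$ by $p=0$ and $f=0$. A $\Gc$-structure is a foliation with a nonsingular, holonomy invariant, analytic transverse vector field $Z=\partial_z$.

A connection on the normal bundle of an $\Ac$-structure is \emph{adapted} if its matrix in the coordinate frames is a combination of $du_1,\dots,du_{n-1}$. This does not depend on the chart, because the Jacobians depend only on $u$. For a $\Gc$-structure it says that the connection is a Bott connection whose covariant derivative along $Z$ is the Lie derivative. The curvature of an adapted connection lies in the ideal generated by $n-1$ one-forms, so all Chern forms of weight $n$ vanish.

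\begin{lemma}\label{rel}
The class $\Delta\alpha$ has a lift to $H^*(\Bb\Gamma_n,\Bb\Ac;\R)$ with the following property. Let $M$ be a framed foliated space whose foliation is refined to a $\Gc$-structure near $M'\subset M$. Then the pullback of the lift to $(M,M')$ is represented by $\alpha(\theta)$, for any Bott connection $\theta$ that is adapted near $M'$. In this representative each $h_i$ may be changed by an element of $\Nc$ and by an exact form.
\end{lemma}

\begin{proof}
The universal Bott connection on a simplex of the nerve is the barycentric average of the trivial connections of the charts at its vertices. On the nerve of $\Ac$ it is adapted. The universal form $\alpha$ therefore vanishes there, and defines the lift. Any two Bott connections adapted near $M'$ are joined by a segment of such connections, so they give the same relative class. The last assertion holds because $Q_I(\Omega)$ is closed, vanishes near $M'$, and annihilates $\Nc$.
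\end{proof}

\subsection{The closing lemma}

Dividing a $\Gc$-structure by $Z$ gives a foliation of codimension $n-1$. If $\nu'$ is its normal bundle, the original normal bundle is isomorphic to $\nu'\oplus\R$, canonically up to a contractible choice. This defines a retraction
\[
r:\Bb\Gc\longrightarrow\Bb\Gc^0 ,
\]
which forgets $f$. We also write $r$ for its composite with a classifying map.

\begin{proposition}\label{close}
For every $q$ there is an integer $N_q\ne0$ with the following property. Let $(M,M')$ and $\theta$ be as in Lemma~\ref{rel}, and let $z\in H_q(M,M';\Z)$ satisfy $r_*\partial z=0$. Then there is a class $\hat z\in H_q(\Bb\Gamma_n;\Z)$ such that
\[
\langle\Delta\alpha,\hat z\rangle=N_q\int_z\alpha(\theta)
\]
for all $\alpha$ of the form \eqref{alpha}. The same holds with real coefficients.
\end{proposition}

\begin{proof}
Let $\sigma$ be the automorphism of $\Gc$, and of $\Bb\Gc$, induced by the dilation $(u,z)\mapsto(u,2z)$. It preserves $\Gc^0$, and $r\sigma$ is homotopic to $r$. Since the dilation belongs to $\Ac$, the inclusion $\iota:\Bb\Gc\to\Bb\Ac$ is homotopic to $\iota\sigma$.

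The nerve of $\Gc$ is the product of $\R$ with the nerve of the \'etale groupoid on $\R^{n-1}$ whose arrows are the pairs of germs $(g,f)$. By~\cite{Mo}, $B\Gc$ is therefore weakly equivalent to the classifying space of the following category. The objects are the open balls $U\subset\R^{n-1}$. An arrow $U\to U'$ is an orientation preserving analytic embedding $g$ together with a function $f\in C^\omega(U)$. The automorphism $\sigma$ doubles $f$, and $B\Gc^0$ corresponds to the subcategory $\mathcal C$ where $f=0$.

The whole category is the Grothendieck construction of the presheaf of abelian groups $C^\omega$ on $\mathcal C$. Hence there is a spectral sequence
\[
E^2_{a,b}=H_a\big(\mathcal C;\wedge^b_\Z C^\omega\big)\quad(b\ge1)\ \Longrightarrow\ H_{a+b}(B\Gc,B\Gc^0;\Z),
\]
in which $\sigma$ acts on the row $b$ as multiplication by $2^b$. Together with the Serre spectral sequence of the frame bundle, this shows that $H_{q-1}(\Bb\Gc,\Bb\Gc^0;\Z)$ is annihilated by $p(\sigma)$, where
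\[
p(t)=\prod_{b=1}^q(t-2^b)^q .
\]

Let $x\in H_{q-1}(\Bb\Gc;\Z)$ be the image of $\partial z$. Then $p(\sigma)x$ comes from $\Bb\Gc^0$, and $r_*p(\sigma)x=p(1)r_*x=0$. So $p(\sigma)x=0$, and consequently $p(1)\iota_*x=0$. Put $N_q=p(1)$. The image of $N_qz$ in $H_q(\Bb\Gamma_n,\Bb\Ac;\Z)$ has zero boundary, so it comes from an absolute class $\hat z$. Lemma~\ref{rel} gives the value of $\Delta\alpha$ on $\hat z$.
\end{proof}

\section{Construction of the cycles}

We record characteristic numbers in the graded ring $R=\R[b_1,b_2,\dots]$, where $\deg b_i=i$. Put $b(t)=1+\sum b_it^i$. A polynomial $P$ of weight $d$ in the $c_i$ is identified with a linear form on $R_d$, by requiring that its value at the Chern roots $z_1,\dots,z_N$ be
\[
P(z_1,\dots,z_N)=\langle P,\,b(z_1)\cdots b(z_N)\rangle .
\]
Writing $[t^d]$ for the coefficient of $t^d$, we set
\[
\varphi_d=[t^d]\,b(t)^2,\qquad p_{l,j}=[t^{l+1-j}]\,b(t)^{l+1},\qquad p_l=p_{l,1}.
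\]
Modulo decomposable elements $\varphi_d\equiv2b_d$ and $p_l\equiv(l+1)b_l$. So each of the families $\{\varphi_d\}_{d\ge1}$ and $\{p_l\}_{l\ge1}$ freely generates $R$.

\subsection{Projective foliations}

This subsection recalls a classical example~\cite{Baker,KT}. Let $l\ge1$, and foliate $\SL_{l+1}(\R)$ by the fibres of the map $g\mapsto ge_0/|ge_0|\in S^l$. Let $\vartheta=(\vartheta_{pq})_{0\le p,q\le l}$ be the Maurer--Cartan form. The forms $\vartheta_{p0}$, $p\ge1$, generate $\Nc$ and frame the normal bundle. Put
\[
\eta=-\vartheta_{00},\qquad \xi=d\eta=\sum_{p\ge1}\vartheta_{0p}\vartheta_{p0},\qquad
\zeta_i=\varepsilon_i\tr\vartheta^{2i-1}\quad(i\ge2).
\]
The $\zeta_i$ are closed. If $\vartheta'=(\vartheta_{pq})_{p,q\ge1}$, then $\theta=\vartheta'+\eta\Id$ is a Bott connection. All these data descend to the closed manifold $Y_l=\Lambda_l\backslash\SL_{l+1}(\R)$, where $\Lambda_l$ is a torsion-free cocompact lattice~\cite{Borel}.

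\begin{lemma}\label{proj}
\begin{enumerate}
\item One has $h_1=(l+1)\eta$ and $\det(1+\Omega)=(1+\xi)^{l+1}$.
\item For $i\ge2$ one has $\varepsilon_i\tr\theta^{2i-1}\equiv\zeta_i$ modulo $\Nc$. For $i>l$ one has $\zeta_i\in\Nc$.
\item The form $\eta\,\xi^l\,\zeta_2\cdots\zeta_l$ is a volume form.
\end{enumerate}
\end{lemma}

\begin{proof}
The curvature is $\Omega=\xi\Id+K$, with $K_{pq}=-\vartheta_{p0}\vartheta_{0q}$. From $\tr K^i=(-1)^{i+1}\xi^i$ we get $\det(1+tK)=(1-t\xi)^{-1}$, and (1) follows. Modulo $\Nc$ the matrix $\vartheta$ is block triangular, and for $i\ge2$ both traces in (2) reduce to $\tr\vartheta'^{\,2i-1}$. These forms vanish for $i>l$, while their product for $1\le i\le l$ is a volume element of $\mathfrak{gl}_l$. Since $\eta=\tr\vartheta'$, and $\xi^l$ is a nonzero multiple of $\prod_p\vartheta_{0p}\vartheta_{p0}$, this proves (2) and (3).
\end{proof}

\begin{corollary}\label{Pn}
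If $\Delta\alpha=0$, then $\langle Q_I,p_n\rangle=0$ for every $I$, and the form $\alpha(\theta)$ vanishes identically on $\SL_{n+1}(\R)$.
\end{corollary}

\begin{proof}
On $Y_n$ one has $\alpha(\theta)=(n+1)\sum_I\langle Q_I,p_n\rangle\,\eta\,\zeta_I\,\xi^n$. Multiply by the product of the $\zeta_i$ with $2\le i\le n$, $i\notin I$, and integrate.
\end{proof}

\subsection{Cycles with functions as coefficients}

Let $Y=Y_{l_0}\times\dots\times Y_{l_r}=\Lambda\backslash G$, with the product foliation, of codimension $m=\sum l_f$. We write $\eta_f,\xi_f,\zeta_{i,f}$ for the forms coming from the factor $f$, and $h_1^Y$, $c_1^Y$ for the forms of the product connection. The transverse model is $T=\prod S^{l_f}$.

Let $\Wc=C^\omega(T)$, regarded as a discrete $\Lambda$-module, and consider the bundle
\[
E=G\times_\Lambda B\Wc\longrightarrow Y
\]
with the foliation pulled back from $Y$. On the simplex $[f_1|\cdots|f_p]$ of $B\Wc$ use the coordinates $1\ge t_1\ge\dots\ge t_p\ge0$. The forms
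\[
y_E=f_1\,dt_1+\dots+f_p\,dt_p
\]
are compatible with the face maps and define a $1$-form on $E$. Modulo $\Nc$ it is locally the differential of the function $\sum t_if_i$, which is defined up to an element of $\Wc$. The same is true of each $\eta_f$, with the local primitive $-\log|g_fe_0|$. In particular $\eta_f$ defines a class in $H^1(Y;\Wc)$.

\begin{lemma}\label{meas}
For every closed form $\omega$ on $Y$ there is a class $e\in H_*(E;\Z)$ such that
\[
\int_e y_E\wedge a=\int_Y\eta_0\cdots\eta_r\wedge\omega\wedge a
\]
for all closed forms $a\in\Nc^m$ on $Y$ of complementary degree.
\end{lemma}

\begin{proof}
Triangulate $Y$. The cells of $E$ are the products $s\times[f_1|\cdots|f_p]$, with $s$ a simplex of $Y$. Sending $s\times[f]$ to $s\otimes f$ and all other cells to zero defines a chain map
\[
\Psi:C_*(E;\Z)\longrightarrow C_{*-1}(Y;\Wc).
\]
The Serre spectral sequence of $E$ has $E^2_{a,b}=H_a(Y;\wedge^b_\Z\Wc)$. Doubling in $\Wc$ acts on the row $b$ by $2^b$, and the rows $b\ge1$ are rational vector spaces. So all differentials vanish. As $\Psi$ induces the projection onto the row $b=1$, it is surjective in homology.

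Only the cells with $p=1$ contribute to the integral of $y_E\wedge a$. Up to sign this integral is thus the value on $\Psi e$ of the cochain $s\otimes f\mapsto\int_sfa$, which is a cocycle because $fa$ is closed.

Since $\Wc$ is an algebra, we may form the product $\kappa=[\eta_0]\cdots[\eta_r][\omega]$ in $H^*(Y;\Wc)$. Choose $e$ with $\Psi e=\pm[Y]\cap\kappa$. The forms modulo $\Nc$ resolve the sheaf of smooth functions constant along the leaves, and in this resolution $\kappa$ is represented by $\eta_0\cdots\eta_r\wedge\omega$. Multiplication by $a$ is a chain map from this resolution to the de Rham complex, and it extends $f\mapsto fa$. The usual comparison of simplicial and de Rham cochains now identifies the value of our cocycle on $[Y]\cap\kappa$ with the right hand side, up to sign.
\end{proof}

\subsection{The residue along a zero section}\label{secres}

Fix $s\ge1$ and put $n=2s+m$. Let $\Sigma=Y_1/\SO(2)$, a closed surface, which we take to be of odd genus. The standard representation of $\Lambda_1$ gives a flat plane bundle over $\Sigma$, with a metric whose unit circle bundle is $Y_1$. Its Euler number is even, so its sum with a trivial line is trivial.

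Let $V=V_1\times\dots\times V_s$ be the product of $s$ copies of this bundle, with flat connection $\nabla$. Write $v=(v_a)$ for the fibre variable and $r_a=|v_a|$. Where $r_a\neq0$,
\[
\langle\nabla v_a,v_a\rangle/r_a^2=d\log r_a-\beta_a ,
\]
where $\beta_a$ is the form $\eta$ of the $a$th circle bundle. Choose $\lambda_1,\dots,\lambda_s>0$, and let $A$ act on $V_a$ as the scalar $\lambda_a$. For real $\tau$ and $c$ put
\[
y=\tau y_E+c\,\eta_0 .
\]

We foliate $M=V\times E\times\SO(n)$ by adjoining the components of $\nabla v+yAv$ to the ideal $\Nc$ of $E$. If $\psi$ is a local primitive of $y$ as above, the transverse coordinates are those of $T$ together with $v'=e^{\psi A}v$. The foliation is therefore transversely analytic. Its normal bundle is $V\oplus\R^m$. We frame it by trivializing the bundles $V_a\oplus\R$ one after another, which is possible since $m\ge1$, and then rotating the frame by the variable in $\SO(n)$.

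The linear transverse vector field $Z=Av'$ is holonomy invariant, and defines a $\Gc$-structure off the zero section. Its quotient foliation does not depend on $y$, and the framing varies continuously with $y$. So the homotopy class of $r$ is independent of $\tau$ and $c$.

Take a partition of unity $\rho_0,\dots,\rho_s$ on $V$, depending only on the radii. We require that $\rho_0$ have compact support and that $\rho_a$ vanish near $r_a=0$ for $a\ge1$. Set
\[
\ty=\rho_0\,y+\sum_{a=1}^s\lambda_a^{-1}\rho_a(\beta_a-d\log r_a).
\]
Let $\theta$ be the direct sum of $\nabla+\ty A$ and the connection of $Y$. The form
\[
y-\ty=\sum_{a=1}^s\rho_a\,\frac{\langle\nabla v_a+\lambda_ayv_a,\,v_a\rangle}{\lambda_ar_a^2}
\]
belongs to $\Nc$ and has the value $1-\rho_0$ on $Z$. Thus $\theta$ is a Bott connection. Where $\rho_0=0$, its matrix in the transverse coordinates has the value $-A$ on $Z$. This is the matrix of the Lie derivative, so $\theta$ is adapted there. Moreover
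\begin{equation}\label{forms}
h_1=\tr A\cdot\ty+h_1^Y,\qquad
\det(1+\Omega)=\prod_a(1+\lambda_a\,d\ty)^2\prod_f(1+\xi_f)^{l_f+1}.
\end{equation}

Let $u_i=\varepsilon_i\tr(g^{-1}dg)^{2i-1}$ on $\SO(n)$. For even $i<n$ these classes are nonzero multiples of distinct generators of the exterior algebra $H^*(\SO(n);\Q)$. The others vanish.

\begin{lemma}\label{hi}
For $i\ge2$, the form $h_i$ on $M$ is congruent to $\sum_f\zeta_{i,f}+u_i$ modulo $\Nc$ and exact forms.
\end{lemma}

\begin{proof}
By \eqref{hmod}, $h_i$ is congruent modulo $\Nc$ to a fixed multiple of the transgression of $\tr\Omega^i$ between $\theta$ and the trivial connection of the framing. This transgression is additive under direct sums and, up to exact forms, along chains of connections. We pass from $\theta$ to the trivial connection in four steps.

Removing $\ty A$ contributes a multiple of $\ty(d\ty)^{i-1}$, which lies in $\Nc$. Trivializing the connection of $Y$ contributes $\sum_f\zeta_{i,f}$, by Lemma~\ref{proj}. Trivializing the flat connection of each $V_a\oplus\R$ contributes a form of degree $2i-1\ge3$ pulled back from a surface, which is zero. Rotating the frame contributes $u_i$.
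\end{proof}

\begin{lemma}\label{fibre}
There is a constant $C\neq0$ such that, for $d\ge2s$,
\[
\int_V(d\ty)^d=\frac{C\,(dy)^{d-2s}}{\lambda_1^2\cdots\lambda_s^2},\qquad
\int_V\ty\,(d\ty)^d=\frac{C\,y\,(dy)^{d-2s}}{\lambda_1^2\cdots\lambda_s^2}.
\]
For $d<2s$ both integrals vanish.
\end{lemma}

\begin{proof}
We integrate over the dense open set $(\R_+\times Y_1)^s$. A term of top degree along it contains $\beta_a\,d\beta_a$ for every $a$, and exactly $s$ radial differentials. In $d\ty$, each undifferentiated $\beta_a$, $y$ or $d\log r_a$ comes with a factor $d\rho$. Hence the part of $(d\ty)^d$ of top degree along $V$ is zero for $d<2s$, and otherwise equals
\begin{equation}\label{mu}
\mu_d=\frac{d!}{(d-2s)!}\,(\rho_0\,dy)^{d-2s}\prod_{a=1}^s\lambda_a^{-2}\rho_a\,d\rho_a\,\beta_a\,d\beta_a .
\end{equation}

In $\ty(d\ty)^d$ the first factor may supply $\rho_0y$, which gives $\rho_0\,y\mu_d$. It may instead supply $\rho_a\beta_a/\lambda_a$. The missing radial differential then comes from $d\rho_0\wedge y$, and since $\sum_{a\ge0} d\rho_a=0$ the result is $\rho_a\,y\mu_d$. No other term has top degree along $V$, so the total is $y\mu_d$.

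The map $(\rho_1,\dots,\rho_s)$ sends the space of radii onto the standard simplex with degree one, and the integral of $\rho_0^{d-2s}\rho_1\cdots\rho_s$ over the simplex is $(d-2s)!/d!$. The formulas follow, with $C=\pm(\int_{Y_1}\eta\, d\eta)^s$.
\end{proof}

Now fix $I\subset\{2,\dots,n-1\}$, and assume $l_0\ge k(I)$. Write $I=I_{\rm odd}\cup I_{\rm even}$. Let $\omega$ be the product of all the forms $\zeta_{i,f}$ with $2\le i\le l_f$, except the $\zeta_{i,0}$ with $i\in I_{\rm odd}$. Let $e$ be the class given by Lemma~\ref{meas}. Choose $w\in H_*(\SO(n);\Z)$ on which $\prod_{i\in I_{\rm even}}u_i$ is the only nonvanishing monomial in the $u_i$. Let $D\subset V$ be a disc bundle containing the support of $\rho_0$ in its interior, and put
\[
F_\alpha(\tau)=\int_{D\times e\times w}\alpha(\theta).
\]
By Proposition~\ref{close}, applied to the difference of the relative cycles with parameters $\tau$ and $0$, there are integral classes $\hat z_\tau$ in $\Bb\Gamma_n$ such that
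\begin{equation}\label{values}
\langle\Delta\alpha,\hat z_\tau\rangle=N_q\big(F_\alpha(\tau)-F_\alpha(0)\big)\qquad\text{for all }\alpha .
\end{equation}

\begin{proposition}\label{res}
The function $F_\alpha$ is a polynomial of degree at most $n+1$. Up to a nonzero factor independent of $\alpha$, $c$ and the $\lambda_a$, its derivative $F'_\alpha(0)$ equals
\[
\sum_{j=1}^{l_0+1}j\,c^{\,j-1}\sum_{\substack{d_1,\dots,d_s\ge0\\ \sum d_a=2s+j}}\ \prod_a\lambda_a^{d_a-2}\,
\big\langle c_1Q_I,\ \varphi_{d_1}\cdots\varphi_{d_s}\,p_{l_0,j}\,p_{l_1}\cdots p_{l_r}\big\rangle .
\]
\end{proposition}

\begin{proof}
Consider one summand $h_1h_{I'}Q$ of $\alpha$. By Lemmas~\ref{rel} and~\ref{hi} we may replace $h_{I'}$ by the closed form
\[
H=\prod_{i\in I'}\Big(\sum_f\zeta_{i,f}+u_i\Big).
\]
For a polynomial $P$ in the $c_i$, let $P_d$ be the closed form on $Y$ which is the coefficient of $t^d$ in
\[
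\Big\langle P,\ \prod_ab(\lambda_at)^2\prod_fb(\xi_f)^{l_f+1}\Big\rangle .
\]
By \eqref{forms} one has $Q(\Omega)=\sum_dQ_d\,(d\ty)^d$. So Lemma~\ref{fibre} turns the integral into $C\prod\lambda_a^{-2}$ times
\[
\int_{e\times w}\ \sum_{i\ge0}\ (\tau\tr A\cdot y_E+\gamma)\,(\tau\,dy_E+c\,\xi_0)^i\,Q_{2s+i}\,H,
\qquad\gamma=c\tr A\cdot\eta_0+h_1^Y .
\]
This is a polynomial in $\tau$. In its linear term we may replace $\gamma\,dy_E$ by $y_E\,d\gamma$, by Stokes' theorem. Now
\[
d\gamma=c\tr A\cdot\xi_0+c_1^Y,\qquad (c_1Q)_d=\tr A\cdot Q_{d-1}+c_1^YQ_d .
\]
The linear term therefore becomes
\[
\sum_{j\ge1}j\,c^{\,j-1}\int_{e\times w}y_E\,\xi_0^{\,j-1}\,(c_1Q)_{2s+j}\,H .
\]

The form $\xi_0^{j-1}(c_1Q)_{2s+j}$ has degree $m$ in the $\xi_f$. It is thus a multiple of $\prod\xi_f^{l_f}$, with coefficient
\[
\sum_{\sum d_a=2s+j}\ \prod_a\lambda_a^{d_a}\,\big\langle c_1Q,\ \varphi_{d_1}\cdots\varphi_{d_s}\,p_{l_0,j}\,p_{l_1}\cdots p_{l_r}\big\rangle .
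\]
By Lemma~\ref{meas}, it remains to integrate $\prod_f\eta_f\xi_f^{l_f}\wedge\omega\wedge H$ over $Y\times w$. By Lemma~\ref{proj} and the choice of $\omega$ and $w$, the only monomial of $H$ that can contribute is
\[
\prod_{i\in I_{\rm odd}}\zeta_{i,0}\prod_{i\in I_{\rm even}}u_i .
\]
It occurs exactly when $I'=I$, and its contribution is then nonzero.
\end{proof}

\subsection{A cycle from the rational projective group}

For $r\ge2$, the theorem of Borel and Yang~\cite{BY} says that the continuous real cohomology of $\SL_r(\R)$ maps isomorphically onto the real cohomology of the discrete group $\SL_r(\Q)$. Let
\[
\Yc_r=E\SL_r(\Q)\times_{\SL_r(\Q)}\SL_r(\R).
\]
Up to homotopy this is an $\SO(r)$-bundle over $B\SL_r(\Q)$. Comparing spectral sequences, we see that the invariant forms give an isomorphism
\[
H^*(\Yc_r;\R)\cong H^*(\mathfrak{sl}_r)=\wedge(\zeta_2,\dots,\zeta_r).
\]

\begin{proposition}\label{cap}
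Let $n\ge2$. If $\Delta\alpha=0$, then $Q_I(\Id_n)=0$ for every $I$ not containing $n$.
\end{proposition}

\begin{proof}
The projective foliation of $\SL_{n+1}(\R)$ induces a framed foliation of $\Yc_{n+1}$. Let
\[
H=\{\diag(t^{-n},t\,h)\,;\ t>0,\ h\in\SL_n(\R)\}.
\]
This group acts on the affine chart $\{x_0=1\}\cong\R^n$ as $\GL^+_n(\R)$. Let $g_1$ be the translation by $e_1$. Up to homotopy, the homotopy quotient of the coset $Hg_1$ by the group generated by $\SL_n(\Q)$ and $\diag(2^{-n},2\Id)$ is $S^1\times\Yc_n$. It maps to $\Yc_{n+1}$, and the $\zeta_i$ pull back to classes on $\Yc_n$. Hence, for every $w\in H_*(\Yc_n;\R)$, the cycle $S^1\times w$ bounds in $\Yc_{n+1}$.

Attach the collar $[0,1]\times S^1\times w$ to a bounding chain. We obtain a relative cycle $z$ of the mapping cylinder. On the collar the transverse model is $\R^n\setminus0$ and the holonomy is linear, so the Euler vector field $Z$ defines a $\Gc$-structure. The quotient foliation and the framing are invariant under the homotheties in $H$. So $r$ factors through $\Yc_n$, and $r_*\partial z=0$.

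On $Hg_1$ the projective connection is the flat Maurer--Cartan form $\Theta$ of $\GL_n^+(\R)$. The entry $\Theta_{11}$ lies in $\Nc$ and has the value $1$ on $Z$. On the collar we use the connection $\Theta-\rho\,\Theta_{11}\Id$, where $\rho$ increases from $0$ to $1$. It is adapted at the free end, and its curvature is $-d(\rho\Theta_{11})\Id$.

Write $\Theta=\vartheta+dx\Id$, where $\vartheta$ is the Maurer--Cartan form of $\SL_n(\R)$ and $x$ is a coordinate on the circle. In the notation of Lemma~\ref{proj} for $l=n-1$, one has $\Theta_{11}=dx-\eta$. Modulo $\Nc$ one has $h_1\equiv n\,dx$, and $h_i\equiv\zeta_i$ for $i\ge2$. By Corollary~\ref{Pn} only the collar contributes to the integral of $\alpha$. Up to nonzero factors in the individual terms, we get
\[
\int_z\alpha(\theta)=\sum_IQ_I(\Id_n)\int_w\eta\,\xi^{n-1}\zeta_I .
\]
The left side vanishes by Proposition~\ref{close}. By Lemma~\ref{proj}, the forms $\eta\xi^{n-1}\zeta_I$ are zero when $n\in I$, and the others are linearly independent in $H^*(\mathfrak{sl}_n)$. Since $w$ is arbitrary, the proposition follows.
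\end{proof}

\section{Independence and variation}

\subsection{The span of the residues}

Let $n\ge3$, and let $k$ be zero or odd. Denote by $L_k\subset R_{n+1}$ the span of the elements
\begin{equation}\label{gens}
\varphi_{d_1}\cdots\varphi_{d_s}\;p_{l,j}\;x
\end{equation}
of degree $n+1$ in which $x\in R$, $s\ge1$, $d_a\ge0$, and
\[
\sum d_a=2s+j,\qquad l\ge\max(k,1),\qquad 1\le j\le l+1 .
\]
The $p_l$ generate $R$. By Proposition~\ref{res}, the numbers $F'_\alpha(0)$ attached to $I$ thus vanish for all choices of $s$, $l_f$, $c$ and $\lambda_a$ exactly when $c_1Q_I$ annihilates $L_{k(I)}$.

Define the \emph{excess} of a monomial $\prod\varphi_{d_a}$ to be $\sum\max(d_a-2,0)$.

\begin{lemma}\label{span}
\begin{enumerate}
\item $L_k$ contains every monomial of degree $n+1$ and excess greater than $k$.
\item If $k=0$ or $n\ge3k+6$, then $L_k$ contains every monomial of degree $n+1$ and positive excess.
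\end{enumerate}
\end{lemma}

\begin{proof}
Write a monomial of excess $j\ge1$ as $Ux$, where $U$ is the product of its factors $\varphi_d$ with $d\ge3$, and $x\in\R[\varphi_1,\varphi_2]$. If $U$ has $s$ factors, then $\deg U=2s+j\le3j$.

(1) If $j\ge2$, take $l=j-1$ in \eqref{gens}, so that $p_{l,j}=1$. If $j=1$, then $k=0$ and $U=\varphi_3$. In this case $x$ has degree $n-2>0$, and so lies in the ideal generated by the $p_l$.

(2) We may assume that $k$ is odd. We use descending induction on $j\le k$. Put
\[
l=k+1,\qquad \nu=(l+1)/2\notin\Z,\qquad e=l+1-j,
\]
and write $G^\nu_i=[t^i](1+\varphi_1t+\varphi_2t^2)^\nu$. The space $L_k$ contains all multiples of degree $n+1$ of $Up_{l,j}$ and of $Up_{l+1,j}$. When $j\ge2$ it also contains those of $U\varphi_1p_{l,j-1}$. Modulo monomials of excess greater than $j$, these three elements are $Ug_1$, $Ug_2$ and $Ug_3$, where
\[
g_1=G^\nu_e,\qquad g_2=G^{\nu+1/2}_{e+1},\qquad g_3=\varphi_1G^\nu_{e+1}.
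\]

We claim that the available $g_i$ have no common zero in $\C^2\setminus0$.
\begin{itemize}
\item If $\varphi_2=0$, then $g_1=\binom\nu e\varphi_1^e\ne0$.
\item If $\varphi_1=0$ and $e$ is even, then $g_1\ne0$. If $\varphi_1=0$ and $e$ is odd, then $g_2\neq0$, because $(e+1)/2\le\nu+1/2$.
\item If $\varphi_1\varphi_2\neq0$ and $j=1$, then $g_2=(\nu+\frac12)\varphi_1\varphi_2^{l/2}\ne0$.
\item If $\varphi_1\varphi_2\ne0$ and $j\ge2$, a common zero would have $G^\nu_e=G^\nu_{e+1}=0$. In the recurrence
\[
(i+2)G^\nu_{i+2}=(\nu-i-1)\varphi_1G^\nu_{i+1}+(2\nu-i)\varphi_2G^\nu_i
\]
one has $2\nu-i\neq0$ for $i<e$. Running it downwards gives $G_0^\nu=0$, which is false.
\end{itemize}

Substitute $\varphi_1=X_1+X_2$ and $\varphi_2=X_1X_2$. The $g_i$ become binary forms of degree at most $e+2$ without a common zero. Their ideal then contains two coprime forms of degree $e+2$, and hence all forms of degree at least $2e+3$. After symmetrizing, the same conclusion holds in $\R[\varphi_1,\varphi_2]$. Finally
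\[
\deg x\ge n+1-3j\ge3k+7-3j\ge2k+7-2j=2e+3 .
\]
So $Ux$ lies in $L_k$ modulo monomials of greater excess, and these lie in $L_k$ by induction.
\end{proof}

Let $Q_0$ be the component of weight $n$ of $(1+c_1+\dots+c_n)^{1/2}$. As a linear form on $R_n$ it is the evaluation at $b(t)^2=1+t$. It takes the value $1$ on $\varphi_1^n$, and $0$ on the other monomials in the $\varphi_d$.

Multiplication by $c_1$ is dual to the derivation $\partial$ of $R$ given by $\partial b(t)=t\,b(t)$, that is, by $\partial\varphi_d=2\varphi_{d-1}$. Any monomial of degree $n$ other than $\varphi_1^n$ can be written as $\varphi_dx$, where $d\ge2$ is its largest index. Then
\begin{equation}\label{tri}
\partial(\varphi_{d+1}x)=2\varphi_dx+\varphi_{d+1}\,\partial x .
\end{equation}
The excess of $\varphi_{d+1}x$ is one more than that of $\varphi_dx$, and all monomials in the last term have largest index $d+1$.

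\begin{proposition}\label{key}
Let $n\ge3$ and let $I$ be admissible. If all the numbers $F'_\alpha(0)$ attached to $I$ vanish, then $Q_I$ is a multiple of $Q_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{span}, $Q_I$ annihilates all the elements \eqref{tri}. Descending induction on the largest index shows that it annihilates every monomial except $\varphi_1^n$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{A}]
Suppose that $\Delta\alpha=0$, and let $I$ be admissible. By Corollary~\ref{Pn} and Proposition~\ref{cap},
\[
\langle Q_I,p_n\rangle=0,\qquad Q_I(\Id_n)=0 .
\]
For $n=2$ these two linear forms take the values $(9,3)$ and $(4,1)$ on $(c_1^2,c_2)$, so $Q_I=0$.

Let $n\ge3$. By \eqref{values} every $F_\alpha$ is constant. Proposition~\ref{key} then shows that $Q_I$ is a multiple of $Q_0$. Now
\[
\langle Q_0,p_n\rangle=\binom{(n+1)/2}{n},\qquad Q_0(\Id_n)=\binom{n/2}{n}.
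\]
The first number is nonzero for even $n$, and the second for odd $n$. Hence $Q_I=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\mathcal V$ be the span of $\alpha_1,\dots,\alpha_d$, and let $S\subset\mathcal V^*$ be the image of $H_q(\Bb\Gamma_n;\Z)$. Each choice of data in \S\ref{secres} gives a polynomial map $F:\R\to\mathcal V^*$. By \eqref{values}, $N_q(F(\tau)-F(0))\in S$ for every real $\tau$.

Choose finitely many integers $a_1,a_2,\dots$ with $\sum_pa_p\,p\ne0$ and $\sum_pa_p\,p^i=0$ for $2\le i\le n+1$. The corresponding combination of the values at the points $p\tau$ is a fixed nonzero multiple of $\tau F'(0)$. So the group $S$ contains the real span of all the vectors $F'(0)$.

If $\alpha\in\mathcal V$ is annihilated by these vectors, then each $Q_I$ is a multiple of $Q_0$, by Proposition~\ref{key}. But $c_n$ occurs in $Q_0$ with coefficient $1/2$, and does not occur in $Q_I$. So $\alpha=0$, and $S=\mathcal V^*$.
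\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
In the stated degrees all elements of $I$ are at most $n-2\sqrt n\log n$. By the theorem of Erd\H os and Lehner~\cite{EL}, all but a fraction $\epsilon_n\to0$ of the partitions of $n$ have at most $\sqrt n\log n$ parts. For large $n$, the corresponding monomials $\varphi_dx$ differ from $\varphi_1^n$ and have excess at least $k(I)$.

Suppose $\Delta\alpha=0$. By \eqref{values} and Lemma~\ref{span}(1), $Q_I$ annihilates the elements \eqref{tri} attached to these monomials. Those elements are linearly independent, by triangularity. So each $Q_I$ lies in a fixed subspace whose dimension is at most $\epsilon_n$ times the number of partitions of $n$. Summing over $I$ bounds the kernel of $\Delta$ as required.
\end{proof}

\subsection{Applications}

\subsubsection{The characteristic map of $\Hc_n$}

\begin{proof}[Proof of Corollary~\ref{D}]
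Let $X$ be the homotopy quotient of $F\R^n$ by the discrete group $\Diff\R^n$. By~\cite{CM}, $\chi$ is the composite of the characteristic homomorphism $H^*(W_n)\otimes\C\to H^*(X;\C)$ with Connes' map $\Phi$. The latter embeds $H^*(X;\C)$ as a direct summand in the periodic cyclic cohomology of the crossed product~\cite[III.2.$\delta$]{Co}. By Segal's theorem~\cite{Se}, the map from $X$ to the classifying space of framed smooth Haefliger structures is a homology isomorphism. Classes that are independent on analytic structures are independent on smooth ones, so Theorem~\ref{A} applies.
\end{proof}

\subsubsection{The Fuks--Lodder--Kotschick class}

\begin{proof}[Proof of Theorem~\ref{E}]
Replace $\Gamma_n$ by the \'etale groupoid $\Gamma_n'$ of germs, at the points of $\{0\}\times\R^n$, of analytic families $(\epsilon,x)\mapsto(\epsilon,g_\epsilon(x))$. Define $\Ac$, $\Gc$ and $\Gc^0$ in the same way as before. For a family of Bott connections the form $\dot h_1h_1c_1^n$, taken at $\epsilon=0$, is closed. It vanishes if the connections are adapted, and it requires no framing. Lemma~\ref{rel} and Proposition~\ref{close} hold for this class on $B\Gamma_n'$. In their proofs one omits the frames, and replaces $C^\omega(U)$ by the germs of analytic functions along $\{0\}\times U$.

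In \S\ref{secres} take $s=1$, $\lambda_1=1$ and $Y=Y_{n-2}$, and replace the factor $\SO(n)$ by a circle with coordinate $x$. By Lemma~\ref{meas} there is a class $e$ with
\[
\int_ey_E\,(c_1^Y)^{n-2}\ne0 .
\]
For $n=2$, let $Y$ be a point, let $\Wc=\R$, and let $e$ be the loop $[1]$.

Consider the family of foliations defined by $y=\tau y_E+\epsilon\,dx$. Its quotient by $Z$ is independent of $\tau$, and $\dot h_1=2\rho_0\,dx$. The extra factor $\rho_0$ multiplies the integral of each form \eqref{mu} by a positive number. Therefore
\[
\int_{D\times e\times S^1}\dot h_1h_1c_1^n=\sum_{d=2}^n\kappa_d\int_e(2\tau y_E+h_1^Y)\,(\tau\,dy_E)^{d-2}\,(c_1^Y)^{n-d},
\]
where the constants $\kappa_d$ are nonzero and all have the same sign. By Stokes' theorem the coefficient of $\tau$ is
\[
(2\kappa_2+\kappa_3)\int_ey_E\,(c_1^Y)^{n-2}\neq0,
\]
with $\kappa_3=0$ when $n=2$. So the integral is not constant in $\tau$. By the closing lemma, $\dot h_1h_1c_1^n$ is nonzero in $H^{2n+2}(B\Gamma_n';\R)$.

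It is therefore nonzero on some closed manifold $P$ with a $\Gamma_n'$-structure. The graph of this structure is a manifold containing $P$, with a foliation of codimension $n+1$ and a submersion $\epsilon$ that is constant on the leaves and zero on $P$. A neighbourhood of $P$ has the form $W\times(-\epsilon_0,\epsilon_0)$. The foliations induced on the levels of $\epsilon$ form the required family on $W$.
\end{proof}

\end{document}
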